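# Lower Bounds for Semialgebraic Range Counting with Subtraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** In semialgebraic range counting, we preprocess $n$ weighted points in $\mathbb R^d$ so that the total weight inside a query range of constant description complexity can be found quickly. It was conjectured that logarithmic query time is possible with roughly $n^d$ space. Afshani and Cheng refuted this for range *reporting* on a pointer machine and left counting open. A counting structure can subtract, so the sums it uses need not lie inside the query.

We show that the conjecture fails even with subtraction. We work in the group model with bounded coefficients. For planar ranges $y\le\sum_{j=0}^{\Delta}a_jx^j$, query time $n^{o(1)}$ requires $n^{\Delta-o(1)}$ space. Hence no fixed polynomial amount of space suffices for all planar semialgebraic ranges. To our knowledge, this is the first static lower bound for range searching with subtraction that forces polynomial query time at large polynomial space.

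For ranges with $B$ independent parameters, the stored sums must have $n^{B-o(1)}$ terms in total, and this is tight. For example, counting in planar disks needs update time $n^{2-o(1)}$. We also prove a tight bound for dynamic stabbing, and we show that disks need $n^{3-o(1)}$ space in the semigroup model. The main tool is Fourier decoupling.

## 1 Introduction

We study the counting version of the "fast query" problem for semialgebraic ranges. Our main result says that its cost is governed by the number $B$ of parameters of a range, rather than by the dimension $d$ of the points. This holds even if the data structure stores arbitrary signed sums of the weights and cancels them against each other.

In *range counting*, the input is a set of $n$ weighted points, and a query asks for the total weight in a range from a fixed family. In the dual problem, *stabbing counting*, the input is a set of $n$ weighted ranges, and a query asks for the total weight of the ranges containing a point. We write $S(n)$, $Q(n)$ and $U(n)$ for the space, the query time, and the time to change one weight. The notations $O^*(\cdot)$ and $\Omega^*(\cdot)$ hide a factor $n^{\varepsilon}$ for any fixed $\varepsilon>0$.

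### 1.1 Range Counting: A Short Survey

#### 1.1.1 Upper Bounds and the Fast Query Conjecture

With linear space, semialgebraic ranges in $\mathbb R^d$ admit query time $O^*(n^{1-1/d})$, just as simplices do [5]. With logarithmic query time, simplices need only $O^*(n^d)$ space, whereas the known structures for semialgebraic ranges use $O^*(n^B)$ [4].

Agarwal, Matoušek and Sharir [5] asked whether roughly $n^d$ space always suffices. Agarwal [3] singled out the case of counting in planar disks with $O(\log n)$ query time and $O(n^2)$ space.

#### 1.1.2 Lower Bounds without Subtraction

*Semigroups.* Chazelle [9] proved a nearly tight trade-off for simplices in the semigroup model. Bounds for halfspaces followed [6, 8].

*Pointer machines.* Afshani and Cheng [1] showed that fast reporting needs $\Omega^*(n^3)$ space for annuli and $\Omega^*(n^{\Delta+1})$ space for slabs bounded by polynomials of degree $\Delta$. They later treated general polynomials [2]. Their first paper closes by asking for lower bounds for counting.

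All these proofs use the fact that a query must be assembled without cancellation.

#### 1.1.3 Lower Bounds with Subtraction

The classical lower bounds in the group model are logarithmic [15, 20]. Larsen [18] obtained polynomial bounds for *dynamic* problems, assuming that all coefficients are bounded. He called this bound the *multiplicity*. It equals 1 for the standard geometric data structures.

For halfspaces and constant multiplicity, Larsen's result is $U(n)Q(n)=\Omega^*(n^{1-1/d})$. It rests on discrepancy, so it cannot give a bound much larger than $n$, and it says nothing about static space.

With unrestricted coefficients, static lower bounds are tied to matrix rigidity [14]. Strong rigidity and circuit lower bounds were recently proved for the Walsh–Hadamard matrix; see [23, 24] and the references there. We know of no way to derive bounds at large polynomial space from them.

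### 1.2 Our Results

A *2D polynomial range* of degree $\Delta\ge1$ is a set $\{(x,y):y\le P(x)\}$ with $\deg P\le\Delta$. It has $B=\Delta+1$ parameters. Let $W(n)$ be the total number of terms in all the stored sums. For multiplicity $\mu$, we prove

$$W(n)=\Omega^*\!\left(\frac{n^{B}}{(\mu^2Q(n))^{cB}}\right),\qquad S(n),\,U(n)=\Omega^*\!\left(\frac{n^{B-1}}{(\mu^2Q(n))^{cB}}\right),\qquad c=B^2-B+1.$$

Thus, for every constant $C$ there is a planar family for which space $n^C$ and multiplicity $n^{o(1)}$ force query time $n^{\Omega(1)}$. The same bounds hold for every family with $B$ independent parameters, in the sense of Section 4. Table 1 summarizes the results.

**Table 1.** All lower bounds are from this paper. In the group model, $\mu=n^{o(1)}$. The last row assumes $U(n)=n^{o(1)}$, and the others assume $Q(n)=n^{o(1)}$. The upper bounds are for ranges defined by one inequality that is linear in the parameters.

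| Problem | Lower bound | Upper bound |
|---|---|---|
| Counting, group model, space | $\Omega^*(n^{B-1})$ | $O(n^B)$ [10] |
| Counting, group model, number of terms | $\Omega^*(n^{B})$ | $O(n^B)$ [10] |
| Counting, group model, average update time | $\Omega^*(n^{B-1})$ | $O(n^{B-1})$ [10] |
| Counting, semigroup model, space | $\Omega^*(n^{B})$ | $O(n^B)$ [10] |
| Stabbing, group model, query time | $\Omega^*(n^{1-1/B})$ | $O^*(n^{1-1/B})$ [19] |

The results have two limitations. The group model bounds become trivial once $\mu$ exceeds a small power of $n$. Also, the space bound is a factor $n$ below the upper bound. It refutes the conjecture for cubic polynomial ranges ($n^3$) and for ellipses ($n^4$), but for disks it gives only $n^2$. We answer Agarwal's question about space for disks in the semigroup model only.

The proof gives each query a test vector, equal to $+1$ just inside its boundary and $-1$ just outside. Some stored sum used by the query must correlate with this vector. We then show that a bounded vector with $s$ nonzero entries correlates with at most $s$ test vectors, although there are almost $n^B$ of them.

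The first step is the familiar discriminator argument from threshold circuits. The second rests on a local smoothing estimate of a kind that goes back to Wolff [22]; see [12, 16, 17] for closely related estimates. We claim no novelty for this estimate. We derive the form we need from the theorem of Bourgain, Demeter and Guth [7], using the iteration of Pramanik and Seeger [21]. Our contribution is its transfer to a sparse point set and the connection to data structures.

## 2 Preliminaries

Let $\mathcal P$ be a set of $n$ points. A data structure in the (oblivious) *group model* [15, 18] consists of vectors $G_1,\dots,G_S\in\mathbb R^{\mathcal P}$, called *generators*. For a weight vector $w$, it stores the sums $\langle G_i,w\rangle$. For every range $R$ there must be an identity

$$\mathbf 1_{R\cap\mathcal P}=\sum_{i}\alpha_i(R)\,G_i \tag{1}$$

with at most $Q$ nonzero coefficients. The generators and coefficients may depend arbitrarily on $\mathcal P$, and finding them is free. We allow real coefficients, which includes the usual case of integers.

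The structure has *multiplicity* $\mu\ge1$ if all the numbers $|G_i(z)|$ and $|\alpha_i(R)|$ are at most $\mu$. Its *update time* $U$ is the maximum number of generators that are nonzero at one point. Its *number of terms* is $W=\sum_i|\operatorname{supp}G_i|$. So $W/n$ is the average update time, and

$$S\ge W/n,\qquad U\ge W/n. \tag{2}$$

For stabbing, points and ranges exchange roles.

In the *semigroup model* over a faithful semigroup [9], we use only the following property: each set $R\cap\mathcal P$ is the union of the supports of at most $Q$ generators.

In both models, a structure for an input restricts to a structure for any subset. We may therefore pad a hard instance to size $n$.

The first four upper bounds in Table 1 come from hierarchical cuttings [10]. The points become hyperplanes in the parameter space $\mathbb R^B$. A level of the hierarchy has $O(r^B)$ cells, each storing a sum of $O(n/r)$ weights, and $r$ grows geometrically up to $n$. This gives $\mu=1$, $Q=O(\log n)$ and $S,W=O(n^B)$. The last upper bound comes from a partition tree in $\mathbb R^B$ [19].

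### 2.1 A Lower Bound Framework for Range Counting Problems

**Theorem 2.1.** *Let $K\ge 1$ and $k>0$. Suppose there are ranges $R_1,\dots,R_m$ and vectors $h_1,\dots,h_m\in\mathbb R^{\mathcal P}$ such that*

1. *$\langle h_a,\mathbf 1_{R_a\cap\mathcal P}\rangle\ge k/2$ for every $a$;*
2. *for every $G\in[-1,1]^{\mathcal P}$, at most $|\operatorname{supp}G|$ indices $a$ satisfy $|\langle h_a,G\rangle|\ge k/(2K)$.*

*Then every structure for $\mathcal P$ with $\mu^2Q\le K$ has $W\ge m$.*

*Proof.* Take the inner product of (1) for $R_a$ with $h_a$. Since $\sum_i|\alpha_i(R_a)|\le\mu Q$, some $i$ satisfies

$$|\langle h_a,G_i/\mu\rangle|\ge \frac{k}{2\mu^2Q}\ge \frac k{2K}.$$

Charge $a$ to this $i$. By condition 2, generator $i$ is charged at most $|\operatorname{supp}G_i|$ times. ∎

### 2.2 Decoupling

We use the following standard $\ell^p$ form of the decoupling theorem for the moment curve. It follows from the $\ell^2$ form by Hölder's inequality. For $t=1$, it is the interpolation between Plancherel's theorem and the triangle inequality.

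**Theorem 2.2** (Bourgain, Demeter and Guth [7]; see also [13]). *Fix an integer $t\ge1$ and reals $p\ge t(t+1)$, $C_0>0$ and $\eta>0$. Let $f_1,\dots,f_N\in L^p(\mathbb R^t)$. Suppose that the Fourier transform of $f_j$ is supported within distance $C_0N^{-t}$ of the arc*

$$\{(s,s^2,\dots,s^t):(j-1)/N\le s\le j/N\}.$$

*Then, with $C$ depending only on $t,p,C_0,\eta$,*

$$\Big\|\sum_jf_j\Big\|_p^p\le C\,N^{\,p-1-t(t+1)/2+\eta}\sum_j\|f_j\|_p^p.$$

### 2.3 Tail Bounds

Let $X$ be a sum of independent random variables with values in $[0,1]$. We use the Chernoff bounds

$$\Pr[X\ge r]\le2^{-r}\ \text{ for } r\ge6\,\mathbb E X,\qquad\quad \Pr[X<\tfrac12\mathbb EX]\le e^{-\mathbb EX/8}. \tag{3}$$

## 3 2D Polynomial Range Counting and Stabbing

Fix $\Delta\ge1$, and put

$$B=\Delta+1,\qquad p=\Delta(\Delta+1),\qquad c=p+1.$$

For $a=(a_0,\dots,a_\Delta)$, let $P_a(x)=\sum_ja_jx^j$ and $R_a=\{(x,y):y\le P_a(x)\}$.

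### 3.1 2D Polynomial Range Counting

Let $M\ge2$ be an integer and let $\delta=1/M$. Our queries are the $m=M^B$ ranges $R_a$ with

$$a\in\mathcal A=\{0,\delta,2\delta,\dots,1-\delta\}^B.$$

**Definition 3.1.** The *signed slab* of $a$ is the function on $[0,1]\times\mathbb R$ given by

$$h_a(x,y)=h\!\left(\frac{y-P_a(x)}{\delta}\right),\qquad h=\mathbf 1_{(-1,0]}-\mathbf 1_{(0,1]}.$$

A *signed sum of length $L$* is a function $\sum_{a\in\mathcal L}\pm h_a$ with $\mathcal L\subseteq\mathcal A$ and $|\mathcal L|=L$.

Each half of a signed slab has area $\delta$. All the slabs lie in the rectangle $Z=[0,1]\times[-1,\Delta+2]$.

We begin with the smoothing estimate. It implies that a bounded function on $Z$ correlates strongly with only about $1/\delta$ of the $\delta^{-B}$ signed slabs.

**Lemma 3.1.** *For every $\varepsilon>0$ there is $C_1=C_1(\Delta,\varepsilon)\ge1$ such that every bounded measurable function $F$ supported in $Z$ satisfies*

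$$\sum_{a\in\mathcal A}\Big|\int Fh_a\Big|^p\le C_1\,\delta^{\,p-1-\varepsilon}\,\|F\|_p^p.$$

The proof is in Appendix A. We use the following consequence: however much the slabs overlap, large values contribute little to a signed sum.

**Lemma 3.2.** *For every signed sum $f$ of length $L$ and every $\Lambda>0$,*

$$\int_{|f|>\Lambda}|f|\le\left(\frac{C_1M^{\varepsilon}}{\Lambda}\right)^{1/(p-1)}L\delta.$$

*Proof.* Let $J$ be the left side, and put $F=\operatorname{sign}(f)\,\mathbf 1_{|f|>\Lambda}$. Then $J=\int Ff$ and $\|F\|_p^p\le J/\Lambda$. By Hölder's inequality and Lemma 3.1,

$$J^p\le L^{p-1}\sum_{a}\Big|\int Fh_a\Big|^p\le(L\delta)^{p-1}\,C_1M^\varepsilon J/\Lambda.$$

If $J>0$, divide by $J$. ∎

Next we pass to a finite point set. A grid of spacing $\delta$ has about $M^2$ points, which is too many. We show that about $M$ random points suffice.

**Lemma 3.3.** *For every $\varepsilon>0$, $M\ge2$ and $K\ge1$, there is a set $\mathcal P$ of $O(M^{1+2\varepsilon}K^{c})$ points such that the ranges $R_a$ and the vectors $h_a|_{\mathcal P}$, for $a\in\mathcal A$, satisfy both conditions of Theorem 2.1 for some $k$. No point of $\mathcal P$ lies on the graph of any $P_a$ with $a\in\mathcal A$.*

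*Proof.* Set

$$\ell=\lceil\log_2(8m)\rceil,\quad \theta=\frac1{10K\ell},\quad \Lambda=C_1M^\varepsilon\Big(\frac6\theta\Big)^{p-1},\quad H=\frac{288\Lambda}\theta,\quad k=\Big\lceil\frac{H\ell}\theta\Big\rceil.$$

Then $k=O(M^\varepsilon K^{p+1}\ell^{p+2})=O(M^{2\varepsilon}K^c)$. Also $\Lambda\ge1$ and $\ell\le H\le k/(10K)$.

Choose $(\Delta+3)Mk$ points independently and uniformly in $Z$. A region of area $\delta$ receives $k$ points in expectation. Almost surely, no point lies on a graph.

*Two properties of the sample.* We claim that both of the following hold with positive probability.

* **(A)** For each $a$, at least $k/2$ points have $h_a=1$, and at most $12k$ points have $h_a\ne0$.
* **(B)** For each $L$ and each signed sum $f$ of length $L$,
$$\sum_{z\in\mathcal P:\ \Lambda<|f(z)|\le H}|f(z)|\le\theta Lk.$$

By (3), property (A) fails with probability at most $m(e^{-k/8}+2^{-12k})\le1/4$.

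For (B), fix $f$ with $L\ge1$. The sum consists of independent terms in $[0,H]$. By Lemma 3.2 and the choice of $\Lambda$, its expectation is at most $\theta Lk/6$. By (3), it exceeds $\theta Lk$ with probability at most $2^{-\theta Lk/H}\le(8m)^{-L}$. There are at most $(2m)^L$ signed sums of length $L$. So (B) fails with probability at most $\sum_{L\ge1}4^{-L}=1/3$.

Fix a set $\mathcal P$ with both properties. Condition 1 follows from (A), because $\langle h_a,\mathbf 1_{R_a\cap \mathcal P}\rangle$ is the number of points with $h_a=1$.

*Finding points of similar degree.* Suppose that condition 2 fails for some $G\in[-1,1]^{\mathcal P}$. Then the set

$$\mathcal L=\{a:|\langle h_a,G\rangle|\ge k/(2K)\}$$

has size $L>|\operatorname{supp}G|$. Let $f=\sum_{a\in\mathcal L}\operatorname{sign}(\langle h_a,G\rangle)\,h_a$. Then

$$\sum_{z\in\operatorname{supp}G}|f(z)|\ge\langle f,G\rangle\ge\frac{Lk}{2K}.$$

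The *degree* of a point $z$ is the number of $a\in\mathcal L$ with $h_a(z)\ne0$. Points of $\operatorname{supp}G$ of degree at most $H$ contribute at most $LH\le Lk/(4K)$ to the sum.

Split the remaining points into at most $\ell$ classes, with degrees in $(D,2D]$ for $D=H,2H,4H,\dots$. One class $X$ satisfies

$$\sum_{z\in X}|f(z)|\ge\frac{Lk}{4K\ell},\qquad |X|\le\frac{12kL}{D}. \tag{4}$$

The second inequality holds because the degrees sum to at most $12kL$, by (A).

*Reducing the degrees.* Keep each term of $f$ independently with probability $\rho=H/(12D)$. Call the resulting signed sum $f'$. Since $\mathbb Ef'=\rho f$, inequality (4) gives

$$\mathbb E\sum_{z\in X}|f'(z)|\ge\frac{\rho Lk}{4K\ell}. \tag{5}$$

We bound the same expectation from above in three parts.

* Values $|f'(z)|\le\Lambda$ contribute at most $\Lambda|X|$.
* Values in $(\Lambda,H]$ contribute at most $\theta\rho Lk$, because (B) holds for every outcome $f'$.
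* Values above $H$ contribute at most $|X|$. Indeed, the expected number of kept slabs through $z\in X$ is at most $2D\rho=H/6$. So $|f'(z)|>H$ has probability at most $2^{-H}\le1/m$, and $|f'(z)|\le m$ always.

The total is at most

$$2\Lambda|X|+\theta\rho Lk\le\Big(\frac{288\Lambda}{H}+\theta\Big)\rho Lk=\frac{\rho Lk}{5K\ell}.$$

This contradicts (5). ∎

We can now prove the main lower bound.

**Theorem 3.1.** *Every group model structure of multiplicity $\mu$ for 2D polynomial ranges of degree $\Delta=B-1$ satisfies, in the worst case over sets of $n$ points,*

$$W(n)=\Omega^*\!\left(\frac{n^B}{(\mu^2Q(n))^{cB}}\right),\qquad S(n),\,U(n)=\Omega^*\!\left(\frac{n^{B-1}}{(\mu^2Q(n))^{cB}}\right).$$

*Proof.* Put $K=\mu^2Q(n)$. Choose the largest $M$ for which the size bound of Lemma 3.3 is at most $n$. If no $M\ge2$ qualifies, then $n=O(K^c)$ and the claim is trivial. Otherwise $M=\Omega(n^{1-2\varepsilon}/K^c)$.

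Pad the set from Lemma 3.3 to $n$ points. Theorem 2.1 gives $W(n)\ge M^B$. Since $\varepsilon$ is arbitrary, this is the first bound. The other two follow from (2). ∎

In particular, polylogarithmic query time and multiplicity require $\Omega^*(n^\Delta)$ space.

### 3.2 2D Polynomial Range Stabbing

The same instance gives a bound for stabbing, by transposition.

**Theorem 3.2.** *Every group model structure of multiplicity $\mu$ for stabbing counting among $n$ polynomial ranges of degree $B-1$ satisfies*

$$Q(n)=\Omega^*\!\left(\frac{n^{1-1/B}}{(\mu^2U(n))^{c}}\right).$$

*Proof.* Apply Lemma 3.3 with $M=\lfloor n^{1/B}\rfloor$ and $K=\mu^2U(n)$. Take the ranges $R_a$ as input and the points of $\mathcal P$ as queries. The structure gives identities

$$\mathbf 1[z\in R_a]=\sum_i\alpha_i(z)G_i(a).$$

Now regard the vectors $\alpha_i\in\mathbb R^{\mathcal P}$ as generators and the numbers $G_i(a)$ as query coefficients. This is a range counting structure for the ranges $R_a$. It has query time at most $U(n)$, multiplicity $\mu$, and at most $|\mathcal P|Q(n)$ terms. By Theorem 2.1,

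$$Q(n)\ge M^B/|\mathcal P|=\Omega(M^{B-1-2\varepsilon}/K^c).\qquad ∎$$

### 3.3 The Semigroup Model

Without subtraction, an elementary argument recovers the missing factor $n$ in the space bound.

**Theorem 3.3.** *Over any faithful semigroup, every structure for 2D polynomial ranges of degree $B-1$ satisfies*

$$S(n)=\Omega\big(n^B/Q(n)^{B(B+3)/2}\big).$$

*Proof.* Let $k=BQ(n)$ and $Y=\lfloor n/k\rfloor-1$. We may assume $Y\ge1$, since otherwise the bound is trivial. The input points are $(x,y-\tfrac12)$ for integers $1\le x\le k$ and $0\le y\le Y$.

The queries are the ranges $R_a$ with integer coefficients $0\le a_j\le Y/(Bk^j)$. Their number is

$$m\ge \frac{Y^B}{B^Bk^{B(B-1)/2}}.$$

In column $x$, the highest input point of $R_a$ is $(x,P_a(x)-\frac12)$. These $k$ points are covered by at most $Q(n)$ generators supported in $R_a$, so one generator contains at least $B$ of them. Each of these $B$ points is the highest point of that generator in its column.

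Hence the generator and the $B$ columns determine $B$ values of $P_a$, and so they determine $a$. Therefore $S(n)\binom kB\ge m$, which gives the bound. ∎

## 4 Disks, Ellipses and General Ranges

We now show that the hard instances of Section 3 occur, at a small scale, inside any family with $B$ independent parameters.

**Definition 4.1.** A family of ranges in $\mathbb R^d$ has *$B$ independent parameters* if it contains ranges $R^b$, for $b$ near $0\in\mathbb R^B$, with the following property. There are an injective analytic map $\sigma(u,v)\in\mathbb R^d$ and an analytic function $\Phi(u,v,b)$, both defined near the origin, such that

1. $\sigma(u,v)\in R^b$ if and only if $\Phi(u,v,b)\le0$;
2. $\Phi(u,0,0)=0$ for all $u$, and $\partial_v\Phi(0,0,0)>0$;
3. the $B$ functions $u\mapsto\partial_{b_j}\Phi(u,0,0)$ are linearly independent.

**Lemma 4.1.** *Take finitely many planar points and finitely many polynomial ranges of degree $B-1$, with no point on the boundary of a range. Every family with $B$ independent parameters realizes the same containment relation.*

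*Proof.* By the implicit function theorem, near the origin $\Phi\le0$ is equivalent to $v\le\phi(u,b)$, where $\phi$ is analytic and $\phi(u,0)=0$. The functions

$$\phi_j(u)=\partial_{b_j}\phi(u,0)=-\frac{\partial_{b_j}\Phi(u,0,0)}{\partial_v\Phi(u,0,0)},\qquad 0\le j<B,$$

are analytic and linearly independent. So their Wronskian is nonzero at some $u_0$ near $0$. After a linear change of the parameters $b$, we may assume $\phi_j(u_0+s)=s^j+O(s^B)$.

For small $\tau>0$, map each point $(x,y)$ to $\sigma(u_0+\tau x,\ \tau^{2B}y)$. Map each range $R_a$ to $R^b$ with $b_j=\tau^{2B-j}a_j$. Then

$$\phi(u_0+\tau x,b)=\sum_jb_j\phi_j(u_0+\tau x)+O(|b|^2)=\tau^{2B}\big(P_a(x)+O(\tau)\big).$$

The image of the point lies in $R^b$ exactly when $\tau^{2B}y$ is at most this value. The finitely many differences $y-P_a(x)$ are nonzero, so a small enough $\tau$ preserves all containments and non-containments. ∎

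**Theorem 4.1.** *Theorems 3.1, 3.2 and 3.3 hold for every family with $B\ge2$ independent parameters. For $d\ge2$, this includes the following families.*

| Family | $B$ |
|---|---|
| Disks in the plane | $3$ |
| Ellipses in the plane | $5$ |
| Halfspaces in $\mathbb R^d$ | $d$ |
| Balls in $\mathbb R^d$ | $d+1$ |
| Sets $\{F\le0\}$ in $\mathbb R^d$ with $\deg F\le D$ | $\binom{d+D}{d}-1$ |

*Proof.* Both models depend only on the containment relation, and our instances have no point on a boundary. So the first claim follows from Lemma 4.1. It remains to check Definition 4.1 for the listed families.

*Balls and disks.* Take an injective analytic arc $\zeta(u)$ on the unit sphere that lies in no hyperplane. Put

$$\sigma=(1+v)\zeta(u),\qquad \Phi=|\sigma|^2-1-b_0-\sum_{j=1}^db_j\sigma_j.$$

The functions $1,\zeta_1,\dots,\zeta_d$ are independent.

*Ellipses.* Take $\zeta=(\cos u,\sin u)$, and also subtract $b_3\sigma_1^2+b_4\sigma_1\sigma_2$ from $\Phi$. The functions $1,\cos u,\sin u,\cos^2u,\cos u\sin u$ are independent.

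*Degree $D$.* This case includes halfspaces, with $D=1$. Put $N=D^2+1$ and

$$\sigma(u,v)=\big(u^{N^0},u^{N^1},\dots,u^{N^{d-2}},\ u^D+v\big).$$

Extend $F_*=X_d-X_1^D$ to a basis $F_*,F_0,\dots,F_{B-1}$ of the polynomials of degree at most $D$. Let $\Phi=(F_*+\sum_jb_jF_j)\circ\sigma$. Then $\Phi(u,v,0)=v$.

Suppose that a polynomial $F$ of degree at most $D$ vanishes on the curve $\sigma(u,0)$. Substituting $X_1^D$ for $X_d$ in $F$ gives a polynomial of degree less than $N$ in each variable. Its distinct monomials become distinct powers of $u$ on the curve, so it is zero. Thus $F_*$ divides $F$, and by degree $F$ is a scalar multiple of $F_*$. This proves condition 3. ∎

For planar disks, we obtain $S(n)=\Omega(n^3/Q(n)^9)$ in the semigroup model and $W(n)=\Omega^*(n^3/(\mu^2Q(n))^{21})$ in the group model.

## 5 Conclusion and Open Problems

We showed that subtraction with small coefficients does not rescue the fast query conjecture: already in the plane, the space exponent grows without bound with the degree. For ranges with $B$ independent parameters that enter linearly, the number of terms in a fast structure has exponent exactly $B$. Three questions remain.

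First, is the space exponent in the group model $B$ or $B-1$? Our framework cannot decide this. One generator can alternate in sign across about $n$ parallel slabs, and so correlate with all of them. A proof of exponent $B$ would have to use the fact that the other generators of a query must cancel the unwanted slabs.

Second, can the restriction on the multiplicity be removed? A typical sign vector has inner product about $\sqrt k$ with a test vector on $k$ points. So tests of this kind cannot handle multiplicity beyond $\sqrt n$.

Third, we did not optimize the exponent of $Q(n)$. Sharper local smoothing estimates, such as [11] in the case of circles, may reduce it. The full trade-off with subtraction remains open.

## Appendix A: Proof of Lemma 3.1

We may assume $\varepsilon\le1/2$. Constants $C$ depend only on $\Delta$ and $\varepsilon$. All functions $F(x,y)$ below are defined on $[0,1]\times\mathbb R$, are bounded, and decay rapidly in $y$. Their convolutions and Fourier transforms are taken in $y$ only.

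Write $\gamma(x)=(1,x,\dots,x^\Delta)$, so that $P_a(x)=a\cdot\gamma(x)$. Fix a Schwartz function $\chi$ on $\mathbb R^B$ with $|\chi|\ge1$ on $[0,1]^B$ and with Fourier support in the unit ball. For an interval $I\subseteq[0,1]$, define

$$T_IF(a)=\chi(a)\int_IF(x,P_a(x))\,dx,\qquad T=T_{[0,1]}.$$

Apply Hölder's inequality in $x$, and then integrate in $a_0$ before the other parameters. This gives

$$\|T_IF\|_p^p\le C|I|^{p-1}\int_I\int_{\mathbb R}|F(x,y)|^p\,dy\,dx. \tag{6}$$

Suppose the Fourier transform of $F$ is supported in a compact set $E\subset\mathbb R$. By Fourier inversion, the Fourier transform of $T_IF$ is supported in

$$\{\xi\gamma(x)+w:\ \xi\in E,\ x\in I,\ |w|\le1\}. \tag{7}$$

We first treat a single frequency band.

**Lemma A.1.** *Let $\lambda\ge1$. If the Fourier transform of $F$ is supported in $\lambda\le|\xi|\le4\lambda$, then*

$$\|TF\|_p^p\le C\lambda^{-\Delta+\varepsilon}\|F\|_p^p.$$

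*Proof.* Fix a multiple $r$ of $\Delta!$ with $r\ge2\Delta p/\varepsilon$. Put $N=\lfloor\lambda^{1/r}\rfloor$ and $\eta=\varepsilon/2$. Then $N^r\le\lambda\le2^rN^r$.

*Narrow bands.* Take a smooth partition of unity in $\xi$ by translates of one bump function. It splits $F$ into $O(N^\Delta)$ pieces. Each piece has $L^p$ norm at most $C\|F\|_p$, and has Fourier support in

$$|\xi-\xi_0|\le\lambda N^{-\Delta}$$

for some $\xi_0$ with $|\xi_0|\ge\lambda$. By the triangle inequality, it suffices to treat one piece, at the cost of a factor $CN^{\Delta p}$. We call this piece $F$.

*One step.* Let $0\le i<r$ and $I=[x_0,x_0+N^{-i}]\subseteq[0,1]$. Split $I$ into $N$ equal intervals $J$. Put

$$t=t_i=\min\{\Delta,\lfloor r/(i+1)\rfloor\}\ge1.$$

Define a surjective linear map $A:\mathbb R^B\to\mathbb R^t$ by

$$(A\omega)_j=\frac{N^{ij}}{\xi_0}\sum_{l=0}^j\binom jl(-x_0)^{j-l}\omega_l,\qquad1\le j\le t.$$

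With $s=N^i(x-x_0)$, we have

$$A(\xi\gamma(x))=\frac{\xi}{\xi_0}\,(s,s^2,\dots,s^t),\qquad \Big|\frac{\xi}{\xi_0}-1\Big|\le N^{-t}.$$

Since $(i+1)t\le r$, every $w$ with $|w|\le1$ satisfies $|Aw|\le CN^{it}/\lambda\le CN^{-t}$. By (7), the map $A$ therefore sends the Fourier support of $T_JF$ into the $CN^{-t}$-neighborhood of the arc of the moment curve that corresponds to $J$.

Complete $A$ to an invertible linear map, and make the dual change of variables in $a$. Apply Theorem 2.2 in the first $t$ variables, and integrate over the others. The Jacobian appears on both sides and cancels. We obtain

$$\|T_IF\|_p^p\le CN^{\,p-1-t_i(t_i+1)/2+\eta}\sum_J\|T_JF\|_p^p. \tag{8}$$

*Iteration.* For $1\le j\le\Delta$, exactly $r/j$ indices $i$ have $t_i\ge j$. Therefore

$$\sum_{i=0}^{r-1}\frac{t_i(t_i+1)}2=\sum_{j=1}^\Delta j\cdot\frac rj=r\Delta.$$

Apply (8) for $i=0,\dots,r-1$, and then apply (6) to the intervals of length $N^{-r}$. This gives

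$$\|TF\|_p^p\le CN^{r(p-1-\Delta+\eta)}N^{-r(p-1)}\|F\|_p^p\le C\lambda^{-\Delta+\varepsilon/2}\|F\|_p^p.$$

The factor $N^{\Delta p}$ lost in the splitting is at most $\lambda^{\varepsilon/2}$. ∎

*Proof of Lemma 3.1.* Let $\kappa(s)=\delta^{-1}h(-s/\delta)$. For $a\in\mathcal A$, we have $|\int Fh_a|\le\delta\,|T(F*\kappa)(a)|$. So it suffices to show

$$\|T(F*\kappa)\|_{\ell^p(\mathcal A)}\le C\delta^{-(1+\varepsilon)/p}\|F\|_p. \tag{9}$$

*Splitting the kernel.* Take a Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $\lambda=1,2,4,\dots$, define

$$\widehat{\varphi_\lambda}(\xi)=\widehat\varphi(\xi/(2\lambda))-\widehat\varphi(\xi/\lambda).$$

This function is supported in $\lambda\le|\xi|\le4\lambda$. The series $\kappa=\kappa*\varphi+\sum_\lambda\kappa*\varphi_\lambda$ converges in $L^1$. Since $F$ is bounded, the corresponding series for $T(F*\kappa)$ converges uniformly.

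The kernel $\kappa$ has mean zero, support in $[-\delta,\delta]$, $L^1$ norm $2$, and total variation $4/\delta$. Each $\varphi_\lambda$ also has mean zero. Hence

$$\|\kappa*\varphi\|_1\le C\delta,\qquad\|\kappa*\varphi_\lambda\|_1\le C\min\{\lambda\delta,(\lambda\delta)^{-1}\}. \tag{10}$$

*Sampling on the grid.* If $g$ has Fourier support in a ball of radius $C\lambda$ about the origin of $\mathbb R^B$, then

$$\sum_{a\in\delta\mathbb Z^B}|g(a)|^p\le C\max\{\delta^{-1},\lambda\}^B\,\|g\|_p^p. \tag{11}$$

To see this, write $g=g*\beta_\lambda$, where $\beta_\lambda=\lambda^B\beta(\lambda\,\cdot)$ for a fixed Schwartz function $\beta$. Then $|g|^p\le C\,|g|^p*|\beta_\lambda|$ by Hölder's inequality. Summing over the grid gives (11).

*Summing the bands.* Put $\tau=\lambda\delta$. By (7), (10), (11) and Lemma A.1,

$$\begin{aligned}\|T(F*\kappa*\varphi_\lambda)\|_{\ell^p(\mathcal A)}&\le C\big(\max\{\delta^{-1},\lambda\}^{\Delta+1}\lambda^{-\Delta+\varepsilon}\big)^{1/p}\min\{\tau,\tau^{-1}\}\,\|F\|_p\\&\le C\,\delta^{-(1+\varepsilon)/p}\min\{\tau^{1/2},\tau^{-1/4}\}\,\|F\|_p.\end{aligned}$$

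The last step uses $p\ge2\Delta$ when $\tau\le1$, and $(1+\varepsilon)/p\le3/4$ when $\tau\ge1$. The factors $\min\{\tau^{1/2},\tau^{-1/4}\}$ have a bounded sum over dyadic $\lambda$.

Finally, by (6), (10) and (11), the term $\kappa*\varphi$ contributes at most $C\delta^{1-B/p}\|F\|_p\le C\delta^{-1/p}\|F\|_p$. This proves (9). ∎
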